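\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\pd}{\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eE}{\mathsf{E}}
\newcommand{\eW}{\mathsf{W}}
\newcommand{\eN}{\mathsf{N}}
\newcommand{\eS}{\mathsf{S}}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant
\DeclareMathOperator\curl{curl}
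\DeclareMathOperator\Div{div}
\DeclareMathOperator\dist{dist}

\begin{document}

\title[Knotted structures of every isotopy type on the torus]{Knotted structures of every isotopy type in high-energy Beltrami fields on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cS$ be any finite union of pairwise disjoint closed curves and tubes in the flat torus $\TT^3$. We prove that for every sufficiently large eigenvalue $\la$ of curl there is a field with $\curl u=\la u$ that has a structurally stable set of vortex lines and vortex tubes isotopic to~$\cS$. This removes both hypotheses of a theorem of Enciso, Peralta-Salas and Torres de Lizaur, in which $\cS$ lies in a contractible set and $\la$ is an odd integer. The fields are sums of just three plane waves. It also follows that some ABC flows in $\RR^3$ have vortex tubes of all link types at once.
\end{abstract}
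\maketitle

\section{Introduction}

The equilibria of an ideal fluid are the solutions of the stationary Euler equations
\[
(u\cdot\nabla)u=-\nabla P\,,\qquad \Div u=0\,.
\]
The trajectories of the vorticity $\curl u$ are the {\em vortex lines}\/ of the fluid, and a solid torus whose boundary is invariant under the vorticity is a {\em vortex tube}. The question of how these objects can be knotted and linked goes back to Kelvin. Arnold~\cite{Ar65} suggested that complicated topologies should be sought among {\em Beltrami fields}, the solutions of
\[
\curl u=\la u
\]
with $\la$ a nonzero constant. Etnyre and Ghrist~\cite{EG} found all link types in a Beltrami field on the sphere with a suitably adapted metric. Enciso and Peralta-Salas~\cite{Annals,Acta} realized any finite link, by vortex lines and by thin vortex tubes, in Euclidean space.

On a closed manifold with a given metric, $\la$ has to be an eigenvalue of curl, and only a finite-dimensional space of fields is available. On the flat torus $\TT^3:=(\RR/2\pi\ZZ)^3$ the nonzero eigenvalues are the numbers $\pm|k|$ with $k\in\ZZ^3\setminus\{0\}$. Enciso, Peralta-Salas and Torres de Lizaur~\cite{EPT} proved that any finite union $\cS$ of curves and tubes in the round sphere is realized at every large eigenvalue. On the torus they needed two hypotheses: $\cS$ must lie in a contractible set, and $\la$ must be a large odd integer (or have a square-free square). Their method, now called inverse localization, reproduces a Beltrami field of $\RR^3$ in a ball of radius about~$1/|\la|$. It has since been used to place hyperbolic orbits inside the tubes~\cite{ELP}, to obtain wild dynamics~\cite{BFP}, and to study eigenfunctions of other flat tori~\cite{EGP}. The widest range of eigenvalues we know of is that of Enciso, Peralta-Salas and Romaniega~\cite{EPR}. They show that a random Beltrami field exhibits any given contractible knotted line or tube with probability tending to~$1$ as $\la^2\to\infty$ through integers congruent to $1,2,3,5$ or $6$ modulo~$8$.

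Restrictions of both kinds are inherent in that method. It gives no control outside a small ball, and it requires the multiplicity of $\la$ to tend to infinity. For $\la=2^a$ the multiplicity is always~$6$, and the eigenfields are just rescaled and translated ABC flows.

In this paper we show that neither restriction is needed. A {\em tube}\/ will be a smoothly embedded closed solid torus. As in~\cite{EPT}, a set of vortex lines and tubes is {\em structurally stable}\/ if it persists, up to a diffeomorphism, under $C^4$-small volume-preserving perturbations of the field.

\begin{theorem}\label{T.main}
Let $\cS$ be any finite union of pairwise disjoint closed curves and tubes in~$\TT^3$. For every eigenvalue $\la$ of curl with $|\la|$ large enough, there are a field $u$ with $\curl u=\la u$ and a diffeomorphism $\Phi$ of~$\TT^3$, isotopic to the identity, such that $\Phi(\cS)$ is a structurally stable union of vortex lines and vortex tubes of~$u$.

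Moreover, $u$ is a sum of three real plane waves, and $\Phi(\cS)$ can be taken inside any neighborhood of $\cS$ fixed in advance.
\end{theorem}

Thus the components may have arbitrary homology classes, and may be linked with one another around the torus in any way. The proof also shows that there are ABC flows in $\RR^3$ containing vortex tubes of all link types simultaneously (Theorem~\ref{T.ABC}).

We do not use inverse localization. Instead we perturb a cellular flow so that its separatrices break into a spatially periodic network of transverse heteroclinic orbits. At high frequency this network is so fine that any link can be drawn along it. The orbits obtained in this way are hyperbolic, and the main difficulty is to replace them by elliptic ones, which are surrounded by tubes. We have to do this for all the components with a single parameter. Each component is therefore sent once through a homoclinic tangency, which makes it elliptic on a tiny interval of parameters, and the Newhouse phenomenon is used to nest these intervals. Hitting a short interval requires a long detour over which we have little control, and such a detour could wrap around the torus and change the link type. We prevent this by drawing the link along orbits with very small Lyapunov exponents, so that the intervals are comparatively long and the detours short.

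Several ingredients are known. Melnikov's method has been applied to ABC flows in~\cite{ZKLH}, and ballistic orbits near the cellular limit were found in~\cite{MXYZ}. We rely on Duarte's conservative Newhouse theorem~\cite{Du08}, which was first applied to Beltrami fields by Berger, Florio and Peralta-Salas~\cite{BFP}. The cross form of a hyperbolic passage and the analysis of orbits near a tangency go back to Shilnikov~\cite{Sh} and Gavrilov--Shilnikov~\cite{GS}. For the conservative H\'enon limit, see Mora and Romero~\cite{MR}. We prove the uniform versions that we need.

In Section~\ref{S.main} we introduce the three-wave fields and deduce the main theorem from a statement about them, Theorem~\ref{T.real}. That statement is proved in Section~\ref{S.real} using four propositions, whose proofs occupy Sections~\ref{S.net}--\ref{S.weak}. Section~\ref{S.final} contains the application to ABC flows and some remarks.

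\section{Proof of the main theorem}\label{S.main}

For $\ka\in[-\frac13,\frac12]$ set
\[
\al:=\sqrt{\frac{1+\ka}2}\,,\qquad \be:=\sqrt{\frac{1-\ka}2}\,,\qquad p:=\frac\ka\al\,,\qquad q:=\sqrt{1-p^2}\,.
\]
Then $p^2\leq\frac13$, and the unit vectors
\[
n_1:=(\al,\be,0)\,,\qquad n_2:=(\al,-\be,0)\,,\qquad n_3:=(p,0,q)
\]
are linearly independent, with pairwise scalar products equal to~$\ka$. Given a small constant $\ep>0$ and a parameter $t\in[\frac34,4]$, put
\[
H:=\sin\al x\,\sin\be y+\ep t\cos\al x\,\cos\be y\,,\qquad \theta:=px+qz\,,
\]
and define
\begin{equation}\label{U}
U_{\ka,t}:=(\pd_yH,-\pd_xH,H)+\ep\,(q\sin\theta,\cos\theta,-p\sin\theta)\,.
\end{equation}
This field is a sum of three plane waves with wave vectors $\pm n_j$, and it satisfies $\curl U_{\ka,t}=U_{\ka,t}$.

For a nonzero vector $k=(a,b,c)$ let $\ka(k):=(ab+bc+ca)/|k|^2$. Suppose that $k\in\ZZ^3$ and $\ka(k)\in[-\frac13,\frac12]$. The three cyclic permutations of $k/|k|$ have the same Gram matrix as $n_1,n_2,n_3$ with $\ka=\ka(k)$. After swapping two of them if necessary, they are mapped to $n_1,n_2,n_3$ by a rotation~$R_k$. Hence
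\[
u_{k,t}(\mathbf x):=R_k^{-1}\,U_{\ka(k),t}\big(|k|\,R_k\mathbf x\big)
\]
is a field on $\TT^3$ with $\curl u_{k,t}=|k|\,u_{k,t}$.

Every positive eigenvalue arises in this way. Indeed, by permuting the entries of $k$ and changing their signs we can arrange that $a\geq b\geq-c\geq0$. Then $\ka(k)\leq ab/|k|^2\leq\frac12$. Moreover,
\[
|k|^2\big(1+3\ka(k)\big)=a^2+b^2+c^2+3ab+3c(a+b)
\]
is increasing in $c\in[-b,0]$ and equals $a^2-b^2\geq0$ at $c=-b$.

Let $V$ be a neighborhood of $\cS$. We say that a field {\em realizes $\cS$ in~$V$}\/ if it has a structurally stable set of vortex lines and tubes $\Phi(\cS)\subset V$, with $\Phi$ isotopic to the identity.

\begin{theorem}\label{T.real}
Fix $\ep>0$ small enough. There are an open interval $I\subset[-\frac13,\frac12]$ and an open interval $J$ with the following property. Let $k_n\in\ZZ^3$ be such that $|k_n|\to\infty$, the directions $k_n/|k_n|$ converge, and the numbers $\ka(k_n)$ and their limit belong to~$I$. Take any $\cS$, any neighborhood $V$ of $\cS$ and any interval $J'\subset J$. Then for every large $n$ there is a subinterval of $J'$ on which $u_{k_n,t}$ realizes $\cS$ in~$V$.

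For each $\ka_0\in[-\frac13,\frac12]$ the same holds with $I=\{\ka_0\}$ and a suitable interval~$J$.
\end{theorem}

Let us deduce Theorem~\ref{T.main}. The substitution $u(\mathbf x)\mapsto u(-\mathbf x)$ changes the sign of the eigenvalue, so it suffices to consider $\la>0$. Suppose that the theorem fails, for some $\cS$ and $V$, along a sequence of eigenvalues $\la_n\to\infty$. Write $\la_n^2=4^{a_n}m_n$ with $m_n$ not divisible by~$4$. Then $m_n$ is a sum of three squares, and after passing to a subsequence it is either constant or tends to infinity.

If $m_n$ is constant, choose $k\in\ZZ^3$ with $|k|^2=m_n$ and $\ka(k)\in[-\frac13,\frac12]$. The second part of Theorem~\ref{T.real}, applied to $k_n:=2^{a_n}k$, gives a contradiction.

If $m_n\to\infty$, we use that the directions of the integer vectors of length $\sqrt m$ become equidistributed on the unit sphere as $m\to\infty$ with $m\not\equiv0,4,7\pmod 8$~\cite{Duke,GF,DSP}. So there are vectors $k_n\in\ZZ^3$ of length $\la_n$ whose directions converge to a unit vector $k_\infty$ with $\ka(k_\infty)\in I$. Now the first part of Theorem~\ref{T.real} gives a contradiction, and the main theorem follows.

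\section{Proof of Theorem~\ref{T.real}}\label{S.real}

We write $\mu:=(\ka,t)$ and use the linear coordinates
\[
X:=\frac{\al x}\pi\,,\qquad Y:=\frac{\be y}\pi\,,\qquad Z:=\frac\theta{2\pi}\,.
\]
In these coordinates $U_\mu$ is an analytic family of volume-preserving fields on the fixed torus
\[
M:=\RR^3/\Ga\,,\qquad \Ga:=\{(X,Y,Z)\in\ZZ^3: X+Y\text{ is even}\}\,.
\]
We identify $H_1(M,\ZZ)$ with~$\Ga$. The translation $\tau$ by the vector $(1,0,\frac12)$ takes $U_\mu$ to~$-U_\mu$, so it maps orbits to orbits and reverses their direction.

\subsubsection*{Step 1: A network of heteroclinic orbits}

For $\ep=0$ the function $\psi:=\sin\pi X\sin\pi Y$ is a first integral, and $(\dot X,\dot Y)$ is a positive constant multiple of
\begin{equation}\label{cell}
(\sin\pi X\cos\pi Y,\,-\cos\pi X\sin\pi Y)\,.
\end{equation}
This field orients the edges of the square lattice~$\ZZ^2$. From each even vertex there leave an eastward and a westward edge, and from each odd vertex a northward and a southward one. We denote these four types of edges by $\eE,\eW,\eN,\eS$.

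The {\em column}\/ of the vertex $(i,j)$ is the set $\{|X-i|\leq\frac12,\ |Y-j|\leq\frac12\}$. Fix a small $\si>0$ and let $\cN:=\{|\psi|<\si\}$. This set meets the faces of the columns in vertical strips, one over the midpoint of each edge, which we call {\em gates}. For small $\ep$ the flow crosses each gate transversally, in the direction of its edge. An orbit in $\cN$ therefore determines a path in the oriented lattice. Let $\cN_\eE$ be the open set obtained by removing from $\cN$ the gates of type~$\eW$. Orbits and sets contained in $\cN_\eE$ are called {\em eastbound}. {\em Westbound}\/ ones are defined similarly, and $\tau$ exchanges the two classes.

The relabeling
\begin{equation}\label{relabel}
(X,Y,Z)\mapsto(Y+1,X,-Z)
\end{equation}
preserves the lattice $\Ga$, the involution $\tau$ of $M$, the set $\cN$ and the form of~\eqref{cell}. We allow ourselves to use either labeling.

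\begin{proposition}\label{P.net}
If $\si$ and then $\ep$ are small enough, the following holds for all $\ka\in[-\frac13,\frac12]$ and $t\in[\frac34,4]$.
\begin{enumerate}
\item There are hyperbolic periodic orbits $O_+$ and $O_-=\tau O_+$, of classes $\pm(0,0,1)$, close to the vertical lines over the even and the odd vertices respectively.
\item There is a continuous function $t_*(\ka)>1$ such that, for $t<t_*(\ka)$, each edge carries a transverse heteroclinic orbit in $\cN$ between the periodic orbits at its two ends.
\item For each $\ka$, in one of the two labelings, there is $t\in(\frac34,t_*(\ka))$ at which $O_-$ has an eastbound orbit of quadratic homoclinic tangency that unfolds generically with~$t$.
\item Conjugate the flow by a suitable diffeomorphism of $M$ that is $O(\ep)$-close to the identity and fixes the faces of the columns. Then along each orbit arc in $\cN$ joining two successive gates, some linear function of $(X,Y)$ has positive derivative.
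\end{enumerate}
\end{proposition}

This is proved in Section~\ref{S.net}. From now on $\si$ and $\ep$ are fixed.

\subsubsection*{Step 2: Persistent tangencies}

A {\em basic set}\/ is a compact, transitive, locally maximal hyperbolic set. The next proposition, proved in Section~\ref{S.wild}, provides the sets $I$ and $J$ of Theorem~\ref{T.real}.

\begin{proposition}\label{P.wild}
There are open intervals $I$ and $J$, a labeling, a number $N$, and a continuous family of eastbound basic sets $\La_\mu\supset O_-$, defined on the closure of $I\times J$, with the following property. For each $\mu\in I\times J$ one has $t<t_*(\ka)$, and an unstable leaf and a stable leaf of $\La_\mu$ are tangent along an orbit such that:
\begin{enumerate}
\item it stays at distance at least $1/N$ from $M\setminus\cN_\eE$;
\item it goes from a local unstable manifold of $\La_\mu$ to a local stable manifold in time at most~$N$;
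\item the difference of the curvatures of the leaves, and the speed at which the tangency unfolds with~$t$, are at least $1/N$ in absolute value.
\end{enumerate}
For each $\ka_0$ the same is true with $I=\{\ka_0\}$.
\end{proposition}

\subsubsection*{Step 3: Long orbits through a tangency}

We need estimates that are uniform in the length of an orbit. Let $K$ be a compact hyperbolic set of $U_{\mu_0}$, and let $\varphi_s$ be the flow of this field. For $\zeta\in K$ choose unit vectors $e^s_\zeta,e^u_\zeta$ in the strong stable and unstable directions. The {\em box}\/ at $\zeta$ is the section parametrized by
\[
(\xi,\eta)\mapsto\zeta+\rho\,(\xi e^s_\zeta+\eta e^u_\zeta)\,,\qquad |\xi|,|\eta|<1\,.
\]
A {\em step}\/ is a triple $(\zeta,s,\zeta')$ with $\zeta,\zeta'\in K$, $s\in[s_0,2s_0]$ and $\dist(\varphi_s\zeta,\zeta')<\de$. Its {\em weight}\/ is $\log|D\varphi_s\,e^u_\zeta|$. A {\em chain}\/ is a sequence of consecutive steps, and its weight is the sum of their weights. Any orbit segment in $K$ of duration at least $s_0$ can be cut into a chain.

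An orbit of $U_\mu$ {\em follows}\/ a chain if it crosses the successive boxes, staying close to the orbit segment of each step in between. If $K\subset\cN$ and $\rho$ is small, such an orbit lies in $\cN$ and determines the same lattice path as the chain. Let $\DD$ denote the complex unit disk.

\begin{lemma}\label{L.cross}
One can choose $s_0$ large, then $\rho$ small, and then $\de$ and a complex neighborhood $\cD$ of $\mu_0$ small, so that the following holds. For each finite chain, of weight $\ell$, there are holomorphic functions $A,B$ of $(\xi,\eta',\mu)\in\DD\times\DD\times\cD$, bounded by $\frac1{10}$ and real for real arguments, such that an orbit follows the chain from $(\xi,\eta)$ in the first box to $(\xi',\eta')$ in the last one if and only if
\[
\xi'=A(\xi,\eta',\mu)\,,\qquad \eta=B(\xi,\eta',\mu)\,.
\]
They satisfy
\begin{equation}\label{rates}
|\pd_\xi A|\leq e^{-0.99\ell}\,,\qquad e^{-1.01\ell}\leq|\pd_{\eta'}B|\leq e^{-0.99\ell}\,.
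\end{equation}
If two chains end with a common piece of weight $L$, their functions $A$ differ by at most $2e^{-0.99L}$, whatever the two values of~$\xi$. The same holds for $B$ and $\eta'$ if the chains begin with a common piece.
\end{lemma}

\begin{proof}
Let $\rho\to0$ with $\de$ and the size of $\cD$ much smaller than~$\rho$. The holonomy of a step of weight $\ell_j$ then approaches a linear map $(\xi,\eta)\mapsto(a_j\xi,b_j\eta)$, uniformly over all steps and on bounded complex sets. Here $|b_j|=e^{\ell_j}$, and $|a_j|\leq Ce^{-\ell_j}$ because the flow preserves volume. For large $s_0$ all the weights $\ell_j$ are large. So a step is described by functions $A_j,B_j$ that are bounded by $\frac1{10}$ together with their first derivatives in $(\xi,\eta')$.

For a chain of $n$ steps, with $\xi_0$ and $\eta_n$ given, the equations
\[
\xi_j=A_j(\xi_{j-1},\eta_j)\,,\qquad \eta_{j-1}=B_j(\xi_{j-1},\eta_j)
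\]
are a fixed point problem for a contraction in the supremum norm. Its solution defines $A$ and~$B$. A tangent vector with $d\xi_0=0$ stays in the cone $|d\xi|\leq|d\eta|$, and each step multiplies its second component by $b_j(1+o(1))$. This gives the bounds for $\pd_{\eta'}B$. The same argument in backward time bounds~$\pd_\xi A$. The last assertion follows by applying~\eqref{rates} to the common piece.
\end{proof}

In particular, a backward-infinite chain $c^-$ defines a limit function $A_\infty(\eta,\mu)$, whose graph is a local unstable leaf. A forward-infinite chain $c^+$ likewise defines a local stable leaf $\eta=B_\infty(\xi,\mu)$.

Now fix $\ka$. Let $G=(G_1,G_2)$ be the holonomy along an orbit arc that goes from the last box of $c^-$ to the first box of~$c^+$. Omitting the parameter on the right-hand sides, set
\[
S_\infty(\eta,t):=G_1(A_\infty(\eta),\eta)\,,\qquad g(\eta,t):=G_2(A_\infty(\eta),\eta)-B_\infty(S_\infty(\eta))\,.
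\]
We call $(c^-,G,c^+)$ a {\em generic tangency at $t_1$}\/ if, for some $\eta_1$ with $|\eta_1|\leq\frac12$ and $|S_\infty(\eta_1,t_1)|\leq\frac12$,
\[
g=g_\eta=0\quad\text{and}\quad g_{\eta\eta}\,g_t\neq0\qquad\text{at }(\eta_1,t_1)\,.
\]
A finite chain is {\em $L$-adapted}\/ to it if it begins with an initial piece of $c^+$ and ends with a final piece of $c^-$, both of weight at least~$L$.

A periodic orbit is called {\em twisting}\/ if it is elliptic, has no resonances of order at most~$4$, and has a nonzero first Birkhoff coefficient. The following is proved in Section~\ref{S.window}.

\begin{proposition}\label{P.window}
Let $c$ be a chain of weight $\ell$ that is $L$-adapted to a generic tangency at~$t_1$. If $L$ is large enough, there is an interval of length at least $e^{-3\ell}$, contained in $\{|t-t_1|\leq e^{-L/2}\}$, on which $U_{\ka,t}$ has a twisting periodic orbit that follows $c$ and then the arc of~$G$.

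How large $L$ must be does not depend on $c$. It depends only on the duration of the arc, on lower bounds for $|g_{\eta\eta}|$ and $|g_t|$, on the choices made in Lemma~\ref{L.cross}, and on the distance from $(\ka,t_1)$ to~$\pd\cD$.
\end{proposition}

This applies uniformly to the tangencies of Proposition~\ref{P.wild}. Indeed, suppose that $K\supset\La_{\mu_0}$ and that $\cD$ is small. By structural stability, every orbit of $\La_\mu$ with real $\mu\in\cD$ shadows an orbit of $\La_{\mu_0}$ with an error much smaller than~$\rho$. Outside an arc of bounded duration, the tangent orbit therefore follows chains $c^\pm$ cut from orbits of $\La_{\mu_0}$, and crosses their boxes in $\{|\xi|,|\eta|\leq\frac12\}$. This is a generic tangency with bounds independent of~$\mu$.

\subsubsection*{Step 4: Weakly hyperbolic orbits in prescribed directions}

Call a hyperbolic periodic orbit {\em admissible}\/ if it is eastbound and is joined to $O_-$, in both directions, by transverse eastbound heteroclinic orbits. We write $v\in\Ga$ for its homology class and $e^\chi$ for the modulus of its unstable multiplier.

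\begin{proposition}\label{P.weak}
Let $\ka_0\in I$, let $\nu>0$, and let $d\in\RR^3$ satisfy $|d_Y|<d_X$. Every subinterval of $J$ contains an open interval on which $U_{\ka_0,t}$ has an admissible orbit with
\[
\bigg|\frac v{|v|}-\frac d{|d|}\bigg|<\nu\,,\qquad \chi<\nu|v|\,.
\]
\end{proposition}

The proof is in Section~\ref{S.weak}. We also record an elementary fact. Suppose that $K$ contains $O_\pm$ and the heteroclinic orbits over the four edges. Starting from $O_-$, take the edge $\eN$ or $\eS$ and then the edge $\eE$, making any large numbers of turns around $O_+$ and~$O_-$. Since $O_+$ and $O_-$ have opposite classes, these loops realize all the classes $(1,\pm1,j)$ with $j\in\ZZ$. Concatenating them, we see that
\begin{equation}\label{loops}
\begin{gathered}
\text{every $v\in\Ga$ with $|v_Y|\leq v_X$ and $v_X\geq1$ is the class}\\
\text{of an eastbound closed chain based at a fixed point of $O_-$.}
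\end{gathered}
\end{equation}
These classes form a semigroup that generates the group~$\Ga$. Hence they meet every coset of every subgroup of finite index.

\subsubsection*{Step 5: Drawing the link}

Let $k_n$, $\cS$, $V$ and $J'$ be as in Theorem~\ref{T.real}. Put $\la:=|k_n|$, $\ka_n:=\ka(k_n)$ and $\ka_0:=\lim\ka_n$. By construction there is an affine covering map $\TT^3\to M$ that takes $u_{k_n,t}$ to a multiple of $U_{\ka_n,t}$. Its linear part is $\la T_n$, where $T_n$ converges to an invertible matrix~$T$. Its fibers are $O(1/\la)$-dense in~$\TT^3$.

Consider the link formed by the curves of $\cS$ and the cores of its tubes, and let $m$ be its number of components. It is isotopic to an oriented polygonal link $\cL\subset V$ with the following properties, where for a side $d$ we write $(d_X,d_Y,d_Z):=Td$.
\begin{itemize}
\item[(a)] Each side has length less than $1$ and satisfies $0<|d_Y|<|d_X|$.
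\item[(b)] At a vertex where $d_X$ changes sign, which we call a {\em U-turn}, $d_Y$ does not change sign.
\item[(c)] Each component has three linearly independent sides. It also has four consecutive sides with $d_X>0$, whose middle vertex we call the {\em base vertex}.
\end{itemize}
To see this, start from a polygonal approximation in general position, and cut off the corners at which $d_X$ and $d_Y$ both change sign. Replace each side with $|d_Y|>|d_X|$ by a fine zigzag in the directions $d\pm CT^{-1}(1,0,0)$, with $C$ large, whose first and last segments have the sign of~$d_X$. Finally, subdivide, move a few vertices slightly, and reverse orientations if necessary.

Fix $r\in(0,\frac1{10})$ so that the $r$-neighborhoods of the sides lie in $V$, and those of nonconsecutive sides are disjoint. Let $\nu>0$ be small, to be specified below. In this step, $C$ denotes constants that depend only on $\cL$, $T$ and the family $\La_\mu$, and not on~$\nu$. The terms $O(1)$ may depend on anything except~$n$.

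We apply Proposition~\ref{P.weak} once for each side $d_j$, in nested subintervals of~$J'$. If the side points east, we apply it to $Td_j$. If it points west, we apply it to $-Td_j$ and take the image of the resulting orbit under~$\tau$. We obtain a parameter $\mu_0=(\ka_0,t_0)$, with $t_0$ interior to $J'$, and hyperbolic periodic orbits $P_j$ such that
\begin{equation}\label{Pj}
\bigg|\frac{v_j}{|v_j|}-\frac{Td_j}{|Td_j|}\bigg|<\nu\,,\qquad \chi_j<\nu|v_j|\,.
\end{equation}
Each $P_j$ is eastbound or westbound according to its side. Let $K$ be the union of $\La_{\mu_0}$, the orbits $O_\pm$ and $P_j$, the four edge connections, and the transverse connections between each $P_j$ and $O_-$ or~$O_+$. This is a compact hyperbolic set, and we fix boxes and chains for it as in Lemma~\ref{L.cross}. Each $P_j$ is joined to $O_-$ in both directions by fixed chains, which are eastbound or westbound as $P_j$ is.

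Set $C_1:=2\sum_j|Td_j|$ and
\[
L_i:=20^i\,C_1\nu\la\,,\qquad 1\leq i\leq m\,.
\]
Let $J_0\subset J'$ be a small interval centered at~$t_0$. For large $n$ we construct intervals $J_0\supset J_1\supset\dots\supset J_m$, with $|J_i|\geq e^{-7L_i}$ for $i\geq1$, such that for $t\in J_i$ the field $u_{k_n,t}$ has a twisting orbit $\gamma_i$ running along the $i$th component of~$\cL$.

Suppose that $J_{i-1}$ has been constructed. At the parameter given by $\ka_n$ and the midpoint of $J_{i-1}$, Proposition~\ref{P.wild} provides a generic tangency $(c^-,G,c^+)$. We form a chain $c$ from the following pieces, in this order.
\begin{enumerate}
\item An initial piece of $c^+$ of weight between $L_i$ and $L_i+O(1)$, followed by a chain of bounded length in $\La_{\mu_0}$ that ends on~$O_-$. The latter exists by transitivity.
\item An eastbound loop of bounded length, to be chosen below.
\item For each side $d_j$ of the component, in cyclic order from the base vertex: the chain from $O_-$ to $P_j$, then $N_j$ turns around $P_j$, and then the chain back to~$O_-$. At each U-turn we insert a further loop, described below.
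\item A chain of bounded length in $\La_{\mu_0}$ that starts on $O_-$, followed by a final piece of $c^-$ of weight between $L_i$ and $L_i+O(1)$.
\end{enumerate}

At a U-turn from east to west with $d_Y>0$, the inserted loop runs over the edges
\begin{equation}\label{Uturn}
(\eN\,\eE)^l\ \eN\ (\eW\,\eN)^l\ \eW\,.
\end{equation}
We mark the gate of the middle edge~$\eN$. For the other U-turns we exchange $\eE$ with $\eW$, or $\eN$ with $\eS$, or both. By~(a) and~\eqref{Pj}, the $Y$-component of $v_j$ has the same sign as that of~$Td_j$. Hence we can fix $l$, independently of $n$ and of the numbers $N_j$, so large that
\begin{equation}\label{separate}
\begin{gathered}
\text{the level of $Y$ through the marked gate strictly separates}\\
\text{the lifted lattice paths of the two adjacent sides.}
\end{gathered}
\end{equation}
By~(c), the pieces (1), (2) and (4) are not adjacent to any U-turn.

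It remains to choose the $N_j$ and the loop~(2). Let $h\in2\pi\ZZ^3$ be the sum of the sides of the component. We want the closed curve formed by $c$ and the arc of $G$ to have class $\la T_nh\in\Ga$. First take $N_j$ to be the integer part of $\la|Td_j|/|v_j|$, and omit the loop. The unstable Jacobian on $\La_\mu$ grows at a uniform exponential rate. So the pieces (1) and (4) last a time at most $CL_i+O(1)$, and their lifts to $\RR^3$ have diameter at most $CL_i+O(1)$. Together with~\eqref{Pj}, this shows that for large $n$ the class differs from $\la T_nh$ by a vector of $\Ga$ of length at most $C20^m\nu\la$.

The classes $v_j$ of three independent sides generate a subgroup of finite index in~$\Ga$. By~\eqref{loops}, we can choose the loop (2) from a fixed finite list so that the error lies in this subgroup. We then remove the error by changing the three corresponding numbers~$N_j$. The directions of these three classes are uniformly independent for small $\nu$, so in the end
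\begin{equation}\label{error}
|N_jv_j-\la T_nd_j|\leq C20^m\nu\la\qquad\text{for all }j\,.
\end{equation}

We now fix $\nu$ so that $C20^m\nu$ is much smaller than $r$ and than the lengths of the sides. Then $0<N_j|v_j|\leq2\la|Td_j|$. By~\eqref{Pj}, the weight of $c$ satisfies
\[
\ell\leq2L_i+C_1\nu\la+O(1)\leq\tfrac73L_i\,.
\]
Proposition~\ref{P.window} gives an interval $J_i$ of length at least $e^{-7L_i}$ within distance $e^{-L_i/2}$ of the midpoint of~$J_{i-1}$. For $i\geq2$ this distance equals $e^{-10L_{i-1}}$. Thus $J_i\subset J_{i-1}$ for all $i$ when $n$ is large.

For $t\in J_i$, the twisting orbit in $M$ has class $\la T_nh$. It therefore lifts to closed orbits of $u_{k_n,t}$, with the same return map. Let $\gamma_i$ be a lift that starts within $O(1/\la)$ of the base vertex. For each vertex of the component we mark a gate crossing of $\gamma_i$ at the corresponding junction, using the marked gate at U-turns. The marks cut $\gamma_i$ into arcs, one for each side. By~\eqref{error} and the bound on the pieces (1) and (4), each arc lies in the $r/2$-neighborhood of its side. Each arc is eastbound or westbound according to its side.

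\subsubsection*{Step 6: The isotopy type}

Fix $t\in J_m$. We claim that $\gamma_1\cup\dots\cup\gamma_m$ is an embedded link isotopic to~$\cL$. We deform it in two stages, keeping each arc in the $r$-neighborhood of its side, which is convex. Arcs of nonconsecutive sides can then never meet. So it suffices to check injectivity on each pair of consecutive arcs, and this can be done in a lift to~$\RR^3$.

Apply first the conjugation in part~(4) of Proposition~\ref{P.net}, which moves points of $\TT^3$ by $O(1/\la)$. A lattice path alternates between edges parallel to the two axes, so an eastbound or westbound path never visits a vertex twice. By~\eqref{separate}, the same is true of the path of two consecutive arcs that meet at a U-turn. Hence the subarcs between successive gates lie in different columns. Each subarc is a graph over a linear function, so the linear homotopy to its chord is an isotopy inside its column. This is the first stage.

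The result is a polygon whose vertices lie in the gates. Along each chord, $X$ changes by $\pm\frac12+O(\si)$, with the sign of the edge parallel to the $X$-axis. So $X$ is strictly monotone along each arc, in the same sense as on the corresponding side of~$\cL$. At a U-turn, the value of $Y$ at the marked point strictly separates its values on the two adjacent arcs, by~\eqref{separate}. For large $n$ the link $\cL$ has the same two properties, with the same signs, by (a) and~(b). Both properties are preserved by convex combinations, and together they imply injectivity on consecutive arcs. Hence the linear homotopy to $\cL$, with marked points corresponding to vertices, is an isotopy of polygonal links. This proves the claim.

Each $\gamma_i$ is twisting. By the KAM theorem~\cite{SM}, it is the core of arbitrarily thin invariant solid tori whose boundaries are Diophantine and have nonzero twist. These tori and the nondegenerate orbits $\gamma_i$ are structurally stable, as in~\cite[Section 7.4]{Acta} and~\cite[Section 2]{EPT}. By isotopy extension and the uniqueness of tubular neighborhoods, there is a diffeomorphism isotopic to the identity that maps the curves of $\cS$ to the corresponding orbits $\gamma_i$, and the tubes of $\cS$ to such solid tori inside~$V$. Theorem~\ref{T.real} follows.

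\section{Proof of Proposition~\ref{P.net}}\label{S.net}

Write the field~\eqref{U} as $U^0+\ep U^1$. The vertical lines over the vertices project to two circles in $M$, which consist of zeros of $U^0$ and are normally hyperbolic. Their invariant manifolds lie in the walls $\{\psi=0\}$. By Fenichel's theorem~\cite{Fe}, the circles persist as invariant circles~$O_\pm$. These circles and compact pieces of their invariant manifolds depend on $(\ep,\ka,t)$ with any prescribed finite smoothness.

Since $\nabla\psi$ vanishes on the vertical lines, $\psi=O(\ep^2)$ on $O_\pm$. Thus on these circles
\[
\dot z=\ep(\pm t-p\sin\theta)+O(\ep^2)\,.
\]
As $|p|\leq1/\sqrt3<\frac34$, they are hyperbolic periodic orbits of classes $\pm(0,0,1)$. This proves~(1).

\subsubsection*{The splitting of the walls}
In the gate of an edge $e$ we use $(Z,\psi)$ as coordinates. The unstable manifold of the initial vertex and the stable manifold of the final vertex meet the gate in graphs over $Z\in\RR/\ZZ$. Let $D_e(Z,t)$ be the value of $\psi$ on the first graph minus its value on the second.

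On either manifold $\psi=\ep f+O(\ep^2)$, where $f$ is a function on the wall that vanishes on the corresponding vertical line. Invariance gives $U^0\cdot\nabla f=U^1\cdot\nabla\psi$. We obtain Melnikov's formula
\[
D_e=\ep\int_{-\infty}^\infty U^1\cdot\nabla\psi\,ds+O(\ep^2)\,,
\]
where the integral is taken along the orbit of $U^0$ in the wall, which is horizontal. The error term is $O(\ep^2)$ in $C^3$ with respect to $(Z,t)$.

On the wall $y=0$ we have $\nabla\psi=(0,\dot x,0)$, so for the edges $\eE$ and $\eW$ the integral is
\[
\int_0^{\pm\pi/\al}\big(t\al\sin\al x+\cos(px+qz)\big)\,dx=2t\pm2a_1\cos\Big(qz\pm\frac{\pi p}{2\al}\Big)\,,
\]
where $a_1:=p^{-1}\sin(\pi p/2\al)$, understood as $\pi/2\al$ if $p=0$. On the wall $x=\pi/\al$ we have $\nabla\psi=(-\dot y,0,0)$, so for the edges $\eN$ and $\eS$ it is
\[
-\int_0^{\pm\pi/\be}(t\be\sin\be y+q\sin\theta)\,dy=-2t\mp2a_2\sin\theta\,,\qquad a_2:=\frac{\pi q}{2\be}\,.
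\]
Since $|\pi p/2\al|=\pi|\ka|/(1+\ka)\leq\pi/2$, we have $1/\al\leq a_1\leq\pi/2\al$. Since $q\geq\be\geq\frac12$, we have $\pi/2\leq a_2\leq\pi$. So $a_1$ and $a_2$ lie in a compact subset of $(1,4)$, and
\begin{equation}\label{De}
D_e=\pm2\ep\big(t-a_e\cos(2\pi Z+\phi_e)\big)+O(\ep^2)
\end{equation}
for some phases $\phi_e$. Here the sign is $+$ and $a_e=a_1$ for $\eE,\eW$, while the sign is $-$ and $a_e=a_2$ for $\eN,\eS$.

Consequently each edge has a threshold $t_e=a_e+O(\ep)$, depending continuously on~$\ka$. The function $D_e$ has two simple zeros for $t<t_e$, and a single nondegenerate double zero for $t=t_e$. The symmetry $\tau$ gives $t_\eE=t_\eW$ and $t_\eN=t_\eS$. Part~(2) follows with $t_*:=\min\{t_\eE,t_\eN\}$.

\subsubsection*{An eastbound tangency}
The relabeling~\eqref{relabel} exchanges the two pairs of edges and changes the sign of $\psi$, so it preserves the signs in~\eqref{De}. We may therefore assume that $t_*=t_\eN\leq t_\eE$. Equality can occur, so we cannot assume that any single edge is transverse at~$t_*$.

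The local invariant manifolds of $O_\pm$ divide a neighborhood of these orbits into four quadrants, as the walls do. Note that $\psi<0$ in the quadrant between an incoming edge $\eN$ and the outgoing edge $\eE$ of an even vertex. Also $\psi<0$ in the quadrant between an incoming edge $\eE$ and the outgoing edge $\eS$ of an odd vertex.

Take first $t=t_*$. Then $D_\eN\leq0$, with a double zero. So $W^u(O_-)$ touches $W^s(O_+)$ quadratically from the side of smaller~$\psi$. We claim that $W^u(O_-)$ then contains arcs that converge in $C^2$, from the side of smaller $\psi$, to any compact arc of the branch $\eE$ of $W^u(O_+)$. Indeed, by Moser's normal form~\cite{Mo}, the return map of $O_+$ can be written as
\[
(\xi,\eta)\mapsto\big(\xi/\Omega(\xi\eta),\ \eta\,\Omega(\xi\eta)\big)\,,\qquad \Omega(0)>1\,,
\]
with the relevant quadrant given by $\xi,\eta>0$. The tangent curve can be parametrized by a variable $w$ so that $\xi\eta=w^2$ and $\xi=\xi(w)$, with $\xi(0)>0$. Put $w=\Omega(0)^{-j/2}\omega$. The $j$th iterate of the curve then converges to $(0,\omega^2/\xi(0))$, with all derivatives, on compact sets of $\omega>0$. This proves the claim.

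The position of these arcs relative to $W^s(O_-)$ in the gate $\eE$ is thus given by $D_\eE$ minus a positive, $C^2$-small function. Now $D_\eE$ either has simple zeros or has a nondegenerate minimum equal to zero. In both cases the difference has a simple zero. So at $t=t_*$ there is a transverse homoclinic orbit of $O_-$ with path $\eN\,\eE$. It persists for $t$ near~$t_*$.

Next we use the inclination lemma with parameters~\cite{PT}. Near this homoclinic orbit, $W^u(O_-)$ contains arcs that converge to its own branch $\eS$, in $C^2$ jointly with~$t$. They do so from the side of smaller $\psi$, because the orbit arrives along~$\eE$. Their position relative to $W^s(O_+)$ is given by $D_\eS$ minus a positive, $C^2$-small function. The maximum of $D_\eS$ in $Z$ is nondegenerate, vanishes at $t_*$, and has negative derivative in~$t$. Hence the maximum of the difference vanishes at some $t'<t_*$ close to~$t_*$. This is a quadratic tangency between $W^u(O_-)$ and $W^s(O_+)$ that unfolds generically and has path $\eN\,\eE\,\eS$.

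Finally, at $t'$ the edge $\eE$ carries a transverse connection from $O_+$ to~$O_-$. So $W^s(O_-)$ contains arcs that converge, in the same sense, to the branch $\eS$ of $W^s(O_+)$. At a parameter close to $t'$ we obtain a generically unfolding quadratic homoclinic tangency of $O_-$ with path $\eN\,\eE\,\eS\,\eE$. For small $\ep$ all these orbits lie in $\cN$, and (3) follows.

\subsubsection*{Monotonicity in a column}
Choose a diffeomorphism that is $O(\ep)$-close to the identity in $C^2$, is supported near the vertical lines, and maps $O_\pm$ onto them. Consider the column of an odd vertex, with $(X,Y)$ now centered at the vertex. Up to a constant factor, the conjugated field satisfies
\[
(\dot X,\dot Y)=(-\sin\pi X\cos\pi Y,\ \cos\pi X\sin\pi Y)+O\big(\ep(|X|+|Y|)\big)\,,
\]
and the orbits under consideration satisfy $|XY|=O(\si)$. By symmetry we may assume that the arc enters through $X=-\frac12$ and leaves through $Y=\frac12$.

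For small $\si$ and $\ep$, an orbit in $\cN$ cannot leave the sector $\{Y\leq-|X|/2\}$ in forward time while it is in the column. Likewise, it cannot leave $\{X\geq|Y|/2\}$ in backward time. So the arc avoids both sectors, and along it
\[
\tfrac13(|X|+|Y|)\leq Y-X\leq\tfrac12+O(\si)\,.
\]
Therefore
\[
\dot X+\dot Y=\sin\pi(Y-X)+O\big(\ep(|X|+|Y|)\big)>0\,.
\]
Even vertices are treated by exchanging $X$ and~$Y$. This proves~(4).

\section{Proof of Proposition~\ref{P.wild}}\label{S.wild}

We use the following result. See also~\cite{Go} for an account and a refinement.

\begin{theorem}[Duarte~\cite{Du08}]\label{T.Duarte}
Let $f_t$ be a smooth family of area-preserving surface maps. Suppose that a hyperbolic periodic orbit $O$ of $f_0$ has an orbit of quadratic homoclinic tangency that unfolds generically, and let $\cU$ be a neighborhood of these two orbits. Then there are intervals $\Delta$ arbitrarily close to $0$, and continuous families of basic sets $\La_t\subset\cU$ containing the continuation of~$O$, such that for every $t\in\Delta$ a stable leaf and an unstable leaf of $\La_t$ have a quadratic tangency that unfolds generically.
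\end{theorem}

The tangencies in this theorem are those of a renormalized return map defined inside~$\cU$. So their orbits lie in $\cU$, and only the restriction of $f_t$ to $\cU$ is involved. The theorem therefore applies to the Poincar\'e maps of $U_{\ka,t}$ near the tangency in part~(3) of Proposition~\ref{P.net}, which preserve the flux form. For each $\ka$ we obtain an interval $\Delta_\ka\subset(\frac34,t_*(\ka))$ on which there are eastbound basic sets containing $O_-$, with eastbound tangencies.

Uniformity follows from Baire's theorem. Fix a countable family of open subsets of $M$ that is a basis of the topology and is closed under finite unions. Consider the countably many data that consist of:
\begin{itemize}
\item a labeling, and a member of the family whose closure lies in $\cN_\eE$;
\item a closed rectangle with rational vertices in $\{t<t_*(\ka)\}$, over which this open set isolates a continuous family of basic sets $\La_\mu\supset O_-$;
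\item a positive integer $N$.
\end{itemize}
To each datum associate the set of parameters in the rectangle at which $\La_\mu$ has a tangency satisfying conditions (1)--(3) of the proposition. This set is closed. Indeed, the local leaves depend continuously on the base point in the $C^2$ topology, jointly with the parameter.

For each $\ka$, these closed sets cover $\{\ka\}\times\Delta_\ka$. So one of them contains $\{\ka\}\times J$ for some interval $J$ with rational endpoints. This proves the proposition when $I$ is a point. For a given datum and a given $J$, the set of $\ka$ with this property is closed. These countably many sets cover $[-\frac13,\frac12]$, so one of them contains an open interval~$I$.

\section{Proof of Proposition~\ref{P.window}}\label{S.window}

Let $A,B$ be the functions of the chain~$c$. We label an orbit that follows $c$ by its coordinate $\xi$ in the first box and its coordinate $\eta$ in the last one. These are local coordinates on the section, because $\pd_{\eta'}B\neq0$. The return map $(\xi,\eta)\mapsto(\xi^+,\eta^+)$ along $c$ and the arc of $G$ is given by
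\begin{equation}\label{return}
\begin{aligned}
\xi^+&=S(\xi,\eta):=G_1(A(\xi,\eta),\eta)\,,\\
0&=F(\xi,\eta,\eta^+):=G_2(A(\xi,\eta),\eta)-B(S(\xi,\eta),\eta^+)\,.
\end{aligned}
\end{equation}
All these functions also depend on~$t$. By Lemma~\ref{L.cross},
\begin{equation}\label{close}
|S-S_\infty|+|F-g|\leq Ce^{-0.99L}
\end{equation}
for $\xi,\eta^+\in\DD$ and $(\eta,t)$ in a complex neighborhood of $(\eta_1,t_1)$ of fixed size. Cauchy's estimates give the same bound for the derivatives on smaller sets. Below, $o(1)$ refers to $L\to\infty$ and is uniform in~$c$.

Put $b:=-F_{\eta^+}=\pd_{\eta'}B$. The differential of the return map is
\begin{equation}\label{matrix}
\begin{pmatrix}S_\xi&S_\eta\\ F_\xi/b&F_\eta/b\end{pmatrix}.
\end{equation}
Its determinant is $1$ at a fixed point, since the flux form is preserved. We have $S_\xi=o(1)$. Also $|S_\eta|$ is bounded above and below, because $G$ is a diffeomorphism that maps the unstable leaf to a curve tangent to a graph over~$\xi$.

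A fixed point with trace zero is a solution of
\[
\xi=S(\xi,\eta)\,,\qquad F(\xi,\eta,\eta)=0\,,\qquad F_\eta+bS_\xi=0\,.
\]
By~\eqref{close}, this is a small perturbation of the system $\xi=S_\infty$, $g=0$, $g_\eta=0$ in the unknowns $(\xi,\eta,t)$. The latter has a nondegenerate solution with $(\eta,t)=(\eta_1,t_1)$. So there is a real solution $(\xi_2,\eta_2,t_2)$ within $Ce^{-0.99L}$ of it.

From now on $b$ and the derivatives of $S$ and $F$ are evaluated at this point. There $F_\eta/b=-S_\xi=o(1)$, and the determinant condition gives $S_\eta F_\xi/b=-1+o(1)$. Rescale by setting
\[
\eta=\eta_2+bx\,,\qquad \xi=\xi_2+bS_\eta y\,,\qquad t=t_2+b^2s\,.
\]
By~\eqref{close}, all second derivatives of $F$ in $(\xi,\eta,\eta^+)$ are $o(1)$, except for $F_{\eta\eta}=g_{\eta\eta}+o(1)$. Moreover $F_t=g_t+o(1)$, and the higher derivatives are bounded. Divide the two equations~\eqref{return} by $b$ and $b^2$ respectively. Taylor's formula gives
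\[
y^+=x+o(1)\,,\qquad x^+=-y+g_t\,s+\tfrac12g_{\eta\eta}\,x^2+o(1)\,.
\]
This holds uniformly on bounded complex sets, and hence with all derivatives. After multiplying $x$ and $y$ by $g_{\eta\eta}/2$, the limit is the conservative H\'enon map
\[
x_{j+1}+x_{j-1}=a+x_j^2\,,\qquad a:=\tfrac12g_{\eta\eta}\,g_t\,s\,.
\]

For $a\in[\frac7{16},\frac34]$ this map has a fixed point $x=\cos\phi\in[\frac14,\frac12]$ with multipliers $e^{\pm i\phi}$. There are no resonances of order at most~$4$. Centered at this point, the recurrence is $x_{j+1}+x_{j-1}=2x_j\cos\phi+x_j^2$. Substituting
\[
x_j=R\cos j\omega+R^2(c_0+c_2\cos2j\omega)+O(R^3)\,,
\]
we find $c_0=1/(4-4\cos\phi)$, $c_2=1/(4\cos2\phi-4\cos\phi)$, and
\[
2\cos\omega-2\cos\phi=(2c_0+c_2)R^2+O(R^3)=\frac{(1+4\cos\phi)\,R^2}{4(1-\cos\phi)(1+2\cos\phi)}+O(R^3)\,.
\]
So the first Birkhoff coefficient is nonzero. It depends continuously on the $3$-jet of the map. For large $L$ the return map therefore has a twisting fixed point for all these values of~$a$.

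These values correspond to an interval of $t$ of length at least $b^2/C$, within distance $Cb^2$ of~$t_2$. By~\eqref{rates} we have $e^{-1.01\ell}\leq|b|\leq e^{-0.99\ell}$, and $\ell\geq L$. The proposition follows.

\section{Proof of Proposition~\ref{P.weak}}\label{S.weak}

Throughout this section $\ka=\ka_0$. Admissibility and the two inequalities of the proposition are open conditions on~$t$.

At any $t\in J$ there is an admissible orbit whose direction is as close to $d$ as we wish. To see this, take an eastbound closed chain of a suitable class, as in~\eqref{loops}. The contraction $(\xi,\eta)\mapsto(A,B)$ has a fixed point, which gives a hyperbolic periodic orbit following the chain. Its local invariant manifolds are graphs of slope at most $\frac19$ across the box at $O_-$, so they cross those of $O_-$ transversally. The resulting heteroclinic orbits follow eastbound chains.

It now suffices to prove the following lemma and to apply it finitely many times.

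\begin{lemma}
Let $Q$ be an admissible orbit at $t_1\in J$, with class $v\neq0$ and multiplier of modulus~$e^\chi$. At parameters arbitrarily close to $t_1$ there are admissible orbits $Q'$ whose class $v'$ has direction arbitrarily close to that of $v$, and which satisfy $\chi'/|v'|\leq0.8\,\chi/|v|$.
\end{lemma}

\begin{proof}
We first produce a homoclinic tangency of~$Q$. Let $K$ consist of $\La_{(\ka_0,t_1)}$, the orbit $Q$ and its two connections with~$O_-$. Take a generic tangency $(c^-,G,c^+)$ at $t_1$ from Proposition~\ref{P.wild}. Keep a piece of weight $L$ of each of the chains $c^\pm$. Replace the rest by an eastbound chain that passes through $O_-$ and then stays on $Q$ forever. By Lemma~\ref{L.cross}, this changes the holomorphic function $g$ by $O(e^{-0.99L})$. So for large $L$ the new function has a generic tangency at a parameter $t_2$ as close to $t_1$ as we like. This is an eastbound homoclinic tangency of~$Q$.

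Now apply Lemma~\ref{L.cross} afresh, with $\mu_0=(\ka_0,t_2)$ and $K=Q$. Let $c_0$ be a closed chain that runs along~$Q$. The homoclinic orbit gives a generic tangency at $t_2$ in which $c^\pm$ are infinite repetitions of $c_0$, and $G$ is the holonomy along a fixed eastbound arc. Let $c$ consist of a large number of copies of $c_0$, and let $\ell$ be its weight. This chain is $\ell$-adapted, so \eqref{return}, \eqref{close} and~\eqref{matrix} hold with $L=\ell$.

Set $\vartheta:=e^{-\ell/4}$ and $t:=t_2\pm\vartheta^2$. Choose the sign so that $g(\cdot,t)$ has a real zero $\eta_*$ near the point of tangency. Then $|g_\eta(\eta_*)|$ is comparable to~$\vartheta$. On the circle $|\eta-\eta_*|=\vartheta^2$ we thus have $|g|\geq\vartheta^3/C$, whereas $|F-g|\leq C\vartheta^{3.96}$. By Rouch\'e's theorem, for all $\xi,\eta^+\in\DD$ the equation $F=0$ has a unique solution $\eta=\Theta(\xi,\eta^+)$ inside this circle. On this branch the return map is described by
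\begin{equation}\label{branch}
(\xi,\eta^+)\mapsto(\xi^+,\eta)=\big(S(\xi,\Theta),\Theta\big)\,.
\end{equation}
This holomorphic map sends $\DD\times\DD$ into a bidisk of radius $O(\vartheta^2)$ that stays away from the boundary. By Cauchy's estimates it is a strong contraction there. Its fixed point is real, and gives an eastbound periodic orbit~$Q'$.

At the fixed point, $|F_\eta|$ is comparable to~$\vartheta$. By~\eqref{matrix} and~\eqref{rates}, the modulus of the trace lies between $e^{0.74\ell}/C$ and $Ce^{0.76\ell}$. So $Q'$ is hyperbolic and $\chi'\leq0.76\,\ell+C$. Its class is that of $c$ plus a fixed vector. The quotient of $\ell$ by the norm of the class of $c$ is the value of $\chi/|v|$ at~$t_2$. This gives the assertions about $v'$ and $\chi'$, provided $t_2$ is close to $t_1$ and $\ell$ is large.

It remains to check that $Q'$ is admissible. Given $\eta_0\in\DD$, the equations
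\[
\eta_j=\Theta(\xi_j,\eta_{j+1})\,,\qquad \xi_{j+1}=S(\xi_j,\eta_j)\,,\qquad j\leq-1\,,
\]
have a unique solution, by the contraction property of~\eqref{branch}. This solution is holomorphic in $\eta_0$ and tends to the fixed point as $j\to-\infty$. Hence for real $\eta_0$ the points $(A(\xi_0,\eta_0),\eta_0)$ lie in $W^u(Q')$ and have eastbound backward orbits. They form a holomorphic graph within $2e^{-0.99\ell}$ of the graph of $A_\infty$, which is the local unstable manifold of~$Q$. The latter crosses $W^s(O_-)$ transversally along an eastbound orbit. So for large $\ell$ the same is true of $W^u(Q')$. Solving the equations for $j\geq0$ with $\xi_0$ given, we find in the same way a transverse eastbound connection from $O_-$ to~$Q'$.
\end{proof}

\section{Concluding remarks}\label{S.final}

\subsubsection*{A single ABC flow contains all links}
For $\ka=0$ the wave vectors $n_j$ are orthonormal. Up to a rigid motion, the field~\eqref{U} is then the ABC flow~\cite{Dombre}
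\[
(A\sin z+C\cos y,\ B\sin x+A\cos z,\ C\sin y+B\cos x)
\]
with amplitudes $\frac12(1+\ep t)$, $\frac12(1-\ep t)$ and~$\ep$.

\begin{theorem}\label{T.ABC}
For each small $\ep>0$ there is an interval $J$ such that, for all $t$ in a residual subset of $J$, this ABC flow has the following property. Every finite union of pairwise disjoint closed curves and tubes in $\RR^3$ is isotopic to a structurally stable union of its vortex lines and vortex tubes.
\end{theorem}

\begin{proof}
Shrink the given set into a small ball $V\subset\TT^3$. Apply Theorem~\ref{T.real} with $I=\{0\}$ and $k_n=(n,0,0)$, lift the resulting lines and tubes to $\RR^3$, and rescale. Since $J'$ is arbitrary, the parameters at which the set is realized contain an open dense subset of~$J$. There are only countably many isotopy types, so the theorem follows from Baire's theorem.
\end{proof}

\subsubsection*{Two waves do not suffice to produce this dynamics}
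A Beltrami field $u$ with only two pairs of wave vectors is invariant under translations in some direction~$e$. Then
\[
u\cdot\nabla(u\cdot e)=\tfrac12\,e\cdot\nabla|u|^2=0\,,
\]
so the field has a first integral. Three is thus the least number of waves for which the chaotic dynamics used above can occur.

\subsubsection*{What the proof does not give}
The tubes that we construct are very thin. The lower bound on $|\la|$ depends on $\cS$, and our argument gives no explicit value for it. We do not know whether all isotopy types in $\TT^3$ already occur for a single eigenvalue, although Theorem~\ref{T.ABC} shows that the analogous statement for periodic fields in $\RR^3$ is true.

\begin{thebibliography}{99}

\bibitem{Ar65}
V.I. Arnold, Sur la topologie des \'ecoulements stationnaires des fluides parfaits, C. R. Acad. Sci. Paris 261 (1965) 17--20.

\bibitem{BFP}
P. Berger, A. Florio, D. Peralta-Salas, Steady Euler flows on $\RR^3$ with wild and universal dynamics, Comm. Math. Phys. 401 (2023) 937--983.

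\bibitem{Dombre}
T. Dombre, U. Frisch, J.M. Greene, M. H\'enon, A. Mehr, A.M. Soward, Chaotic streamlines in the ABC flows, J. Fluid Mech. 167 (1986) 353--391.

\bibitem{Du08}
P. Duarte, Elliptic isles in families of area-preserving maps, Ergodic Theory Dynam. Systems 28 (2008) 1781--1813.

\bibitem{Duke}
W. Duke, Hyperbolic distribution problems and half-integral weight Maass forms, Invent. Math. 92 (1988) 73--90.

\bibitem{DSP}
W. Duke, R. Schulze-Pillot, Representation of integers by positive ternary quadratic forms and equidistribution of lattice points on ellipsoids, Invent. Math. 99 (1990) 49--57.

\bibitem{EGP}
A. Enciso, A. Garc\'ia-Ruiz, D. Peralta-Salas, Localization properties of high energy eigenfunctions on flat tori, Int. Math. Res. Not. (2023).

\bibitem{ELP}
A. Enciso, A. Luque, D. Peralta-Salas, Beltrami fields with hyperbolic periodic orbits enclosed by knotted invariant tori, Adv. Math. 373 (2020) 107328.

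\bibitem{Annals}
A. Enciso, D. Peralta-Salas, Knots and links in steady solutions of the Euler equation, Ann. of Math. 175 (2012) 345--367.

\bibitem{Acta}
A. Enciso, D. Peralta-Salas, Existence of knotted vortex tubes in steady Euler flows, Acta Math. 214 (2015) 61--134.

\bibitem{EPR}
A. Enciso, D. Peralta-Salas, \'A. Romaniega, Beltrami fields exhibit knots and chaos almost surely, Forum Math. Sigma 11 (2023) e56.

\bibitem{EPT}
A. Enciso, D. Peralta-Salas, F. Torres de Lizaur, Knotted structures in high-energy Beltrami fields on the torus and the sphere, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017) 995--1016.

\bibitem{EG}
J. Etnyre, R. Ghrist, Contact topology and hydrodynamics III: knotted orbits, Trans. Amer. Math. Soc. 352 (2000) 5781--5794.

\bibitem{Fe}
N. Fenichel, Persistence and smoothness of invariant manifolds for flows, Indiana Univ. Math. J. 21 (1971) 193--226.

\bibitem{GS}
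N.K. Gavrilov, L.P. Shilnikov, On three-dimensional dynamical systems close to systems with a structurally unstable homoclinic curve I, Math. USSR Sb. 17 (1972) 467--485.

\bibitem{GF}
E.P. Golubeva, O.M. Fomenko, Asymptotic distribution of lattice points on the three-dimensional sphere, Zap. Nauchn. Sem. LOMI 160 (1987) 54--71.

\bibitem{Go}
A. Gorodetski, On stochastic sea of the standard map, Comm. Math. Phys. 309 (2012) 155--192.

\bibitem{MXYZ}
T. McMillen, J. Xin, Y. Yu, A. Zlato\v s, Ballistic orbits and front speed enhancement for ABC flows, SIAM J. Appl. Dyn. Syst. 15 (2016) 1753--1782.

\bibitem{MR}
L. Mora, N. Romero, Persistence of homoclinic tangencies for area-preserving maps, Ann. Fac. Sci. Toulouse Math. 6 (1997) 711--725.

\bibitem{Mo}
J. Moser, The analytic invariants of an area-preserving mapping near a hyperbolic fixed point, Comm. Pure Appl. Math. 9 (1956) 673--692.

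\bibitem{PT}
J. Palis, F. Takens, {\em Hyperbolicity and sensitive chaotic dynamics at homoclinic bifurcations}, Cambridge University Press, Cambridge, 1993.

\bibitem{Sh}
L.P. Shilnikov, On a Poincar\'e--Birkhoff problem, Math. USSR Sb. 3 (1967) 353--371.

\bibitem{SM}
C.L. Siegel, J.K. Moser, {\em Lectures on celestial mechanics}, Springer, New York, 1971.

\bibitem{ZKLH}
X.H. Zhao, K.H. Kwek, J.B. Li, K.L. Huang, Chaotic and resonant streamlines in the ABC flow, SIAM J. Appl. Math. 53 (1993) 71--77.

\end{thebibliography}

\end{document}
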